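\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Lc}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Logarithmic decay via tunneling through KAM tori]{Sharp logarithmic energy decay for the damped wave equation on analytic surfaces via tunneling through KAM tori}
\author{Claude}
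\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Damped waves on a flat torus decay polynomially even when some geodesics avoid the damping. On a general manifold only Lebeau's rate $1/\ln t$ is guaranteed, and this rate is known to be sharp in symmetric examples. We show that symmetry is not needed. On every analytic surface with an undamped elliptic closed geodesic of twist type, the optimal rate is $(\ln t)^{-1+o(1)}$. It is exactly $1/\ln t$ for almost every metric in any analytic family along which the rotation number varies. This applies to metrics arbitrarily close to the flat torus, and to a $C^2$-dense set of metrics on the torus and the sphere. The proof constructs quasimodes with errors $e^{-c\lambda}$ without assuming integrability, by showing that a family of KAM tori of positive measure is an exponential barrier.
\end{abstract}
\maketitle
\tableofcontents

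\section{Introduction}

Let $(M,g)$ be a closed, connected, oriented Riemannian surface. By a \emph{damping} we mean a nonnegative $W\in L^\infty(M)$ which is bounded below by a positive constant on some nonempty open set. We study
\begin{equation}\label{DWE}
(\p_t^2-\Delta_g+W\p_t)u=0,\qquad (u,\p_tu)|_{t=0}=(u_0,u_1).
\end{equation}
The energy of a solution, and the optimal decay rate for regular data, are
\[
E(u,t)=\frac12\int_M|\nabla u|^2+|\p_tu|^2,\qquad
r(t)=\sup\big\{E(u,t)^{\frac12}:\|u_0\|_{H^2}+\|u_1\|_{H^1}\le1\big\}.
\]
Under the geometric control condition $r(t)$ decays exponentially \cite{RT}. With no geometric hypothesis, Lebeau's theorem \cite{Leb} (see \cite{Burq}, and \cite{BM} for bounded $W$) gives
\begin{equation}\label{Lebeau}
r(t)\le C/\ln(2+t).
\end{equation}

On the flat torus $\T^2=(\R/2\pi\Z)^2$ this is far from the truth. There $r(t)\le Ct^{-1/2}$ \cite{AL}, and the precise rate is sensitive to the way $W$ vanishes. For instance, Kleinhenz \cite{K} shows that $r(t)\le Ct^{-1}\ln(2+t)^3$ when $W=\exp(-1/(|x|-1)_+)$. It is natural to ask for the sharp rate when the metric is no longer flat and has no symmetry. Our first result answers this for an open set of metrics next to the flat one. We write $f\simeq g$ if $f/g$ is bounded above and below by positive constants for large $t$.

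\begin{theorem}\label{torusthm}
Let $W$ be a damping on $\T^2$ which vanishes near $\{x=0\}$. There is a $C^\infty$-open set $\mathcal U$ of metrics, with the flat metric in its closure, such that
\[
r(t)=(\ln t)^{-1+o(1)}
\]
for every analytic $g\in\mathcal U$, and $r(t)\simeq1/\ln t$ for a dense set of analytic $g\in\mathcal U$.
\end{theorem}

\noindent The general statement is Theorem \ref{mainthm}. For generic metrics see Theorem \ref{genericthm}.

We briefly describe the approach. To match \eqref{Lebeau} one needs quasimodes of frequency $\lambda=1/h$ which avoid the damping and have error $e^{-c/h}$. On a surface of revolution these come from a potential barrier. In general there is no such barrier. A stable geodesic is surrounded only by a Cantor family of KAM tori, and the gaps between the tori may be chaotic. The associated normal forms are only Gevrey in the action variables, and quantizing them gives errors $\exp(-h^{-\sigma})$ with $\sigma$ small.

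Instead we use only that the tori are Lipschitz in the actions and analytic in the angles. This is enough to build a Riesz basis, indexed by a lattice, in which the Laplacian has exponentially decaying matrix entries. At lattice points near KAM tori the off-diagonal entries have an additional factor $h^7$. A weight which grows only on the Cantor set then almost commutes with the Laplacian. The Cantor set has positive measure, so the total growth of the weight is $e^{c/h}$. What remains is to find an energy which does not resonate with the states inside this barrier.

\subsection{Damping which misses a twist geodesic}

\begin{definition}
A prime closed geodesic $\gamma$ is a \emph{twist geodesic} if
\begin{enumerate}
\item its linearized Poincar\'e map has eigenvalues $e^{\pm2\pi i\alpha}$, where $\alpha\in\R$ and $j\alpha\notin\Z$ for $j=1,2,3,4$;
\item $\beta\neq0$ in the leading part $(\theta,I)\mapsto(\theta+2\pi(\alpha+\beta I),I)$ of the Birkhoff normal form of its Poincar\'e map.
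\end{enumerate}
We call $\alpha$ the rotation number.
\end{definition}

These are the usual hypotheses of Moser's stability theorem. They are open, and they hold for generic elliptic closed geodesics \cite{KT}.

\begin{assumption}\label{one}
The curve $\gamma$ is a twist geodesic of $g$, and $g$ is real analytic near $\gamma$.
\end{assumption}

\begin{assumption}\label{family}
The pairs $(g_\tau,\gamma_\tau)$ satisfy Assumption \ref{one} for $\tau$ in an open interval. The geodesics depend analytically on $\tau$, the metrics are jointly analytic in $\tau$ and the base point near the geodesics, and $\alpha(\tau)$ is not constant.
\end{assumption}

\begin{theorem}\label{mainthm}
\begin{enumerate}
\item Under Assumption \ref{one}, let $W$ be a damping whose support misses $\gamma$. Then for every $\e>0$ and all large $t$,
\[
(\ln t)^{-1-\e}\le r(t)\le C(\ln t)^{-1}.
\]
\item Under Assumption \ref{family}, the following holds for almost every $\tau$. For every damping on $(M,g_\tau)$ whose support misses $\gamma_\tau$,
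\[
r(t)\simeq1/\ln t.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item In contrast with the flat torus, neither the regularity of $W$ nor the shape of its support affects these rates.
\item We do not know whether the conclusion of part (2) holds for every metric satisfying Assumption \ref{one}. The loss in part (1) comes only from possible near coincidences of eigenvalues.
\item The proof uses that invariant tori separate the energy surface. We make no claim in higher dimensions.
\end{enumerate}
\end{remark}

\subsection{Exponentially accurate quasimodes}

Theorem \ref{mainthm} is a consequence of the following local result about the Laplacian.

\begin{theorem}\label{qmthm}
\begin{enumerate}
\item Under Assumption \ref{one}, let $\Omega$ be a neighborhood of $\gamma$ and let $\e>0$. For all large $j$ there are $\lambda_j\in[2^{j-1},2^{j+1}]$ and $v_j\in C_c^\infty(\Omega)$ with
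\[
\|v_j\|_{L^2}=1,\qquad\|(\Delta_g+\lambda_j^2)v_j\|_{L^2}\le\exp(-\lambda_j^{1-\e}).
\]
\item Under Assumption \ref{family}, for almost every $\tau$ and every neighborhood $\Omega$ of $\gamma_\tau$, there is $c>0$ such that the same holds with right hand side $e^{-c\lambda_j}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $\mathcal A$ be the generator of \eqref{DWE}, and suppose that $Wv_j=0$. Then
\[
(i\lambda_j-\mathcal A)(v_j,i\lambda_jv_j)=(0,-(\Delta_g+\lambda_j^2)v_j).
\]
So in case (2) the resolvent of $\mathcal A$ grows exponentially along $i\lambda_j$, which is the fastest growth allowed by \cite{Leb}.
\end{remark}

\subsection{Literature Review}

Polynomial rates on flat tori are studied in \cite{AL,DK,Sun,K,DKP}, among other works. On surfaces with Anosov geodesic flow, every smooth damping gives exponential decay of $r(t)$ \cite{DJN}. The sharpness of \eqref{Lebeau} was shown in \cite{Leb} on surfaces of revolution, by separation of variables.

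Quasimodes with error $O(\lambda^{-\infty})$ are classical, both near elliptic closed geodesics \cite{Ral} and on KAM tori \cite{CdV,Laz}. They rule out polynomial decay. The closest results to Theorem \ref{qmthm} are those of Popov \cite{Pop} for KAM tori of analytic Hamiltonians, and of Cardoso and Popov \cite{CP} for elliptic periodic rays in analytic domains. They obtain errors $\exp(-c\lambda^\sigma)$, with a small fixed $\sigma$ determined by a Diophantine exponent. Errors of this size give $r(t)\ge c(\ln t)^{-1/\sigma}$. Errors $e^{-c\lambda}$ are expected in the physics literature on dynamical tunneling, see \cite{BSU}. To our knowledge they have not been proved for generic stable orbits.

Several ingredients of the proof are borrowed. The basis in Section \ref{latticesec} consists of the usual Gaussian beams, and the transport equations in Section \ref{basissec} are those of \cite{CdV,Laz}. The use of exponential weights goes back to Combes and Thomas \cite{CT}. Decay across a nonresonant annulus is a basic step in proofs of Anderson localization \cite{FS}. Separating eigenvalues by varying a parameter follows Wegner \cite{Weg} and Hassell \cite{Has}, and was done for KAM systems by Gomes and Hassell \cite{GH}. We also use the KAM theorem in the form given by P\"oschel \cite{Pos}, and a theorem of Huang \cite{Hu} on rational points. The new ingredients are the basis of Proposition \ref{basisprop}, the barrier estimate of Proposition \ref{barrier}, and the counting argument of Section \ref{everysec}.

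\subsection{Proof Outline}

Section \ref{appsec} applies Theorem \ref{mainthm} to nearly flat tori and to generic surfaces. Section \ref{decaysec} deduces Theorem \ref{mainthm} from Theorem \ref{qmthm}. Section \ref{latticesec} replaces the Laplacian near $\gamma$ by a matrix on a lattice. Section \ref{basissec} constructs the basis adapted to the KAM tori. Section \ref{barriersec} proves that a nonresonant energy produces an exponentially accurate quasimode. Such energies are found in Section \ref{aesec} for almost every metric, and in Section \ref{everysec}, with a thinner barrier, for every metric. Appendix \ref{appendix} states the theorems of P\"oschel and Huang.

\section{Applications}\label{appsec}

\subsection{Nearly flat tori}

\begin{proof}[Proof of Theorem \ref{torusthm}]
For $0<a<1/16$ let $g_a$ be the metric with dual quadratic form
\[
\xi^2+(1+2a(1-\cos x))\eta^2=\eta^2+\xi^2+a\eta^2\big(x^2-\tfrac1{12}x^4+O(x^6)\big).
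\]
The curve $\{x=0\}$ is a closed geodesic. Write $\xi^2+a\eta^2x^2=2\sqrt a\,\eta I$. The average of $a\eta^2x^4$ over a harmonic oscillation is $3I^2/2$, so the normal form is
\[
(\eta+\sqrt aI)^2-(a+\tfrac18)I^2+O(I^3).
\]
Comparing with \eqref{BNF} below, this is a twist geodesic with $\alpha=\sqrt a$ and $\beta=-a-1/8$.

Every metric $g$ in a small $C^\infty$ neighborhood $\mathcal U_a$ of $g_a$ therefore has a twist geodesic which misses the support of $W$. Add $2\tau(1-\cos x)\eta^2$ to the dual form of $g$. When $g=g_a$ the rotation number is $\sqrt{a+\tau}$, so $\alpha'(0)\ne0$ for all $g\in\mathcal U_a$ if $\mathcal U_a$ is small. Both parts of Theorem \ref{mainthm} now apply to the analytic metrics in $\mathcal U=\bigcup_a\mathcal U_a$.
\end{proof}

\subsection{Generic surfaces}

\begin{theorem}\label{genericthm}
On any closed oriented surface, there is a $C^2$-dense set of analytic metrics for which one of the following holds.
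\begin{enumerate}
\item The geodesic flow is Anosov.
\item There is a closed geodesic $\gamma$ such that $r(t)\simeq1/\ln t$ for every damping whose support misses $\gamma$.
\end{enumerate}
On the sphere and the torus only the second case occurs.
\end{theorem}

\begin{proof}
By \cite{CM}, the smooth metrics which are Anosov or have an elliptic closed geodesic are $C^2$-dense. The Anosov property is open, so it survives analytic approximation. It never holds on the sphere or the torus.

By \cite{KT}, arbitrarily small smooth perturbations turn an elliptic closed geodesic into a twist geodesic, and further ones change its rotation number. After approximation we obtain two nearby analytic metrics whose twist geodesics have different rotation numbers. The segment joining them satisfies Assumption \ref{family}, and Theorem \ref{mainthm}(2) applies.
\end{proof}

\section{Quasimodes and energy decay}\label{decaysec}

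\begin{lemma}\label{decaylem}
Let $\lambda\ge2$ and $T\ge1$. Suppose $\|v\|_{L^2}=1$, $Wv=0$ and $\|(\Delta_g+\lambda^2)v\|_{L^2}\le1/T$. Then $r(t)\ge c/\lambda$ for $0\le t\le T$, where $c$ depends only on $(M,g)$.
\end{lemma}

\begin{proof}
Let $u$ solve \eqref{DWE} with data $(v,i\lambda v)$. These data have norm at most $C\lambda^2$ in $H^2\times H^1$. The difference $u-e^{i\lambda t}v$ solves the damped equation with zero data and a source of norm at most $1/T$. By the energy inequality, the square root of its energy is at most $t/(\sqrt2T)$. Hence $E(u,t)^{1/2}\ge(\lambda-1)/\sqrt2$ for $t\le T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The upper bounds are \eqref{Lebeau}. Apply Theorem \ref{qmthm} with $\Omega$ the complement of the support of $W$. Given a large $t$, we can choose $j$ so that the error is at most $1/t$, with $\lambda_j\le C(\ln t)^{1/(1-\e)}$ in case (1) and $\lambda_j\le C\ln t$ in case (2). Now use Lemma \ref{decaylem}.
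\end{proof}

\section{Reduction to a lattice}\label{latticesec}

From now on Assumption \ref{one} holds, and $g$ is scaled so that $\gamma$ has length $2\pi$.

There are two small parameters. We first fix $\mu>0$ small, and then take $h<h_0(\mu)$. A bound written $O(\mu^a)$ is uniform in $\mu$ and $h$, and the strip widths $\rho_0,\rho$ do not depend on $\mu$. Other constants may depend on $\mu$ unless we say otherwise. A vector or an operator is \emph{negligible} if its norm is $O(e^{-c/h})$ for some $c>0$. For a function $f$ on $\T^2$ with a holomorphic extension, we put $\|f\|_\rho=\sup_{|\Im x|<\rho}|f|$.

\subsection{Gaussian beams}

Fermi coordinates $(s,y)\in\T\times(-y_0,y_0)$ define an immersion into $M$, under which the metric becomes $dy^2+J(s,y)^2ds^2$. Conjugating $-h^2\Delta_g$ by $J^{1/2}$ gives
\[
P=(hD_y)^2+hD_s\,b\,hD_s+h^2V,\qquad b=J^{-2}=1+\kappa(s)y^2+O(y^3),
\]
on $L^2(ds\,dy)$. Here $D=-i\p$, $\kappa$ is the curvature along $\gamma$, and $b,V$ are real analytic. After decreasing $y_0$, we extend $b$ and $V$ to real smooth functions on $\T\times\R$ which are bounded with all their derivatives.

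Since $\gamma$ is elliptic, the Jacobi equation $Z''+\kappa Z=0$ has a solution $Z=|Z|e^{i\vartheta}$ such that $\Im(\bar ZZ')=1$, $|Z|$ is periodic, and $\vartheta(s+2\pi)=\vartheta(s)+2\pi\alpha$. This fixes a determination $\alpha>0$ of the rotation number. Let $\Lambda=\Z\times(\Z+\frac12)$, and let $\mathsf h_m$ be the normalized Hermite functions. The functions
\[
e_n=\frac{e^{in_1s-in_2(\vartheta-\alpha s)}}{(2\pi h^{1/2}|Z|)^{1/2}}\exp\Big(\frac{i|Z|'y^2}{2h|Z|}\Big)\,\mathsf h_{n_2-\frac12}\Big(\frac y{h^{1/2}|Z|}\Big),\qquad n\in\Lambda,\ n_2>0,
\]
form an orthonormal basis of $L^2(\T\times\R)$. Define
\[
N_je_n=hn_je_n,\qquad L_\pm e_n=(hn_2\pm h/2)^{1/2}e_{n\pm(0,1)},
\]
and the periodic functions $z=Ze^{-i\alpha s}$, $z_1=Z'e^{-i\alpha s}$. The Hermite recurrences and the Jacobi equation give
\begin{equation}\label{ladder}
\begin{gathered}
y=\frac{zL_++\bar zL_-}{\sqrt2},\qquad hD_y=\frac{z_1L_++\bar z_1L_-}{\sqrt2},\\
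hD_s=N_1+\alpha N_2-\tfrac12\big((hD_y)^2+\kappa y^2\big).
\end{gathered}
\end{equation}
Put $\ell(\xi)=\xi_1-1+\alpha\xi_2$ and $T=hD_s-1$. Then
\begin{equation}\label{Pform}
P=1+2\ell(N)+(b-1-\kappa y^2)+T(b-1)+(b-1)T+TbT+h^2V.
\end{equation}

We identify $e_n$ with $e^{in\cdot x}$, and use this notation for all $n\in\Lambda$. Thus $L^2(\T\times\R)$ becomes a subspace of $\ell^2(\Lambda)$, which is the space of $L^2$ functions that are periodic in $x_1$ and antiperiodic in $x_2$, with normalized measure. Multiplication by $f(s)$ becomes multiplication by $f(x_1)$.

The classical version of \eqref{ladder} is obtained by substituting $x_1,\xi,\xi_2^{1/2}e^{\pm ix_2}$ for $s,N,L_\pm$. This defines coordinates $(x,\xi)$ on phase space. If $\eta$ is the variable dual to $y$, the Liouville form in these coordinates is
\begin{equation}\label{exact}
\xi\cdot dx+d(y\eta/2).
\end{equation}
In particular they are symplectic. We write $p_0(x,\xi)$ for the principal symbol of $P$ in these coordinates.

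It is convenient to rescale the actions. Put
\[
\zeta(\xi)=\frac{100}\mu\big(\ell(\xi),\,\xi_2-\mu\big),\qquad B_j=\{\xi\in\R^2:|\zeta(\xi)|\le j\},
\]
where $|\zeta|$ is the maximum norm. A condition on $\xi$, when imposed on $n\in\Lambda$, always refers to $\xi=hn$.

\begin{lemma}\label{symbollem}
There is $\rho_0>0$ with the following properties. Fix $C_1\ge2+2\alpha$. If $|hn_1-1|\le C_1\mu$ and $0<hn_2\le2\mu$, then $Pe_n=p(x,hn;h)e_n$ up to a negligible error, where
\begin{equation}\label{small}
\|p(\cdot,hn;h)-1-2\ell(hn)\|_{\rho_0}=O(\mu^{3/2}).
\end{equation}
On the complex domain $|\Im x|<\rho_0$, $|\zeta|<50$, the symbol $p$ is holomorphic and has a uniform expansion $p\sim\sum_{j\ge0}h^jp_j$, with $p_1=\frac1{2i}\p_x\cdot\p_\xi p_0$.
\end{lemma}

\begin{proof}
In this proof $C$ does not depend on $\mu$. Let $j_0=\lfloor\mu/(10h)\rfloor$. Let $P^{\rm tr}$ be obtained from $P$ by replacing $b$ and $V$ with their Taylor polynomials in $y$ of degree $j_0$. The Taylor remainders and their first $s$ derivatives are bounded by $(C|y|)^{j_0+1}$ for all real $y$. By \eqref{ladder},
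\begin{equation}\label{moments}
\|y^jv\|\le(C\mu^{1/2})^j\|v\|\quad\text{if $j\le j_0+1$ and $v$ is supported in $0<hn_2\le3\mu$.}
\end{equation}
Hence $(P-P^{\rm tr})e_n$ is negligible. Define $p$ by $P^{\rm tr}e_n=p\,e_n$.

Expand \eqref{Pform} for $P^{\rm tr}$ into words in $L_\pm$. A word of length $j\le j_0+4$ multiplies $e_n$ by
\begin{equation}\label{word}
e^{ilx_2}\prod_{i=1}^j(\xi_2+hl_i)^{1/2},\qquad \xi=hn,\quad |l|,|l_i|\le j.
\end{equation}
The coefficients of the words of length $j$ are holomorphic in $x_1$ on a fixed strip, polynomial in $\xi$ and $h$, and of total size at most $C^{j+1}$. Each letter contributes $O(\mu^{1/2})$ and each factor $T$ contributes $O(\mu)$. Summing the geometric series gives \eqref{small}.

If $|\xi_2-\mu|<\mu/2$, then \eqref{word} is holomorphic in $\xi_2$, and in $h$ for $|h|j\le\mu/4$. By Cauchy's estimate, its Taylor remainder of order $k$ in $h$ is at most $C(4hj/\mu)^k(C\mu^{1/2})^j$. Summing over $j$ gives the expansion.

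Finally, for a symbol $q\sim q_0+hq_1+\cdots$ put $\operatorname{sub}q=q_1-\frac1{2i}\p_x\cdot\p_\xi q_0$. This vanishes for $N_j$, $L_\pm$ and functions of $x_1$. For a composition it equals
\[
q_0\operatorname{sub}q'+q_0'\operatorname{sub}q+\tfrac1{2i}\{q_0,q_0'\}.
\]
So it vanishes for $f(s)y^j$, $(hD_y)^2$ and $hD_s$, and then for the symmetric product $hD_s\,b\,hD_s$.
\end{proof}

\subsection{A finite matrix}

Let $H$ be the compression of $P$ to the span of the $e_n$ with
\[
|\zeta_1|\le10,\qquad-100<\zeta_2\le10,
\]
extended by zero to $\ell^2(\Lambda)$. It is self-adjoint, of rank $O(h^{-2})$. Note that $\zeta_2>-100$ just means $n_2>0$. By \eqref{small}, on this box and up to a negligible operator,
\begin{equation}\label{banded}
H=1+\frac\mu{50}\zeta_1+H_1,\qquad|(H_1)_{mn}|\le O(\mu^{3/2})e^{-\rho_0|m-n|}.
\end{equation}

\begin{lemma}\label{ellipticlem}
If $Hu=Eu$, $\|u\|=1$ and $|E-1|\le\mu/500$, then $u$ is negligible on $\{|\zeta_1|\ge1/4\}$.
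\end{lemma}

\begin{proof}
On $X=\{n:|\zeta_1|\ge1/5\}$ we have $|1+\mu\zeta_1/50-E|\ge\mu/500$. Let $d_n=\sigma\dist(n,\Lambda\setminus X)$. Take $\sigma\in(0,\rho_0/2)$ so small that the error in \eqref{banded} remains negligible after multiplication by $e^d$. By Schur's test,
\[
\frac\mu{500}\|e^du\|_{\ell^2(X)}\le O(\mu^{3/2})\big(\|e^du\|_{\ell^2(X)}+1\big).
\]
So $\|e^du\|_{\ell^2(X)}\le1$, and $d_n\ge c/h$ when $|\zeta_1|\ge1/4$.
\end{proof}

\begin{lemma}\label{transferlem}
Let $v$ be a unit vector supported in $\{|\zeta_1|\le1,\ -100<\zeta_2\le2\}$. There is $\tilde v\in C^\infty(M)$, supported within distance $O(\mu^{1/2})$ of $\gamma$, such that $\|\tilde v\|_{L^2}\ge1/2$ and, for all $E\in\R$,
\[
\|(-h^2\Delta_g-E)\tilde v\|_{L^2}\le C\|(H-E)v\|+Ce^{-c/h}.
\]
\end{lemma}

\begin{proof}
By \eqref{small}, $Pv-Hv$ is negligible. By \eqref{moments} with $j=j_0$, both $v$ and $hD_yv$ are negligible on $|y|\ge2C\mu^{1/2}$. So we may cut $v$ off in $y$ at this scale with negligible error. Multiply by $J^{-1/2}$, and define $\tilde v$ by summing over preimages under the Fermi map. This map is a local isometry with finitely many sheets, so the estimate on the error follows.

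It remains to bound $\|\tilde v\|$ below when $\gamma$ is not simple. Since $\gamma$ is prime, it has finitely many self-intersections, all transversal. By \eqref{ladder}, $\|(hD_s-1)v\|+\|hD_yv\|=O(\mu^{1/2})$. In a chart around a crossing, two branches $v_1,v_2$ of $\tilde v$ therefore satisfy $hDv_i=k_iv_i+O_{L^2}(\mu^{1/2})$, with fixed covectors $k_1\ne k_2$. The product $v_1\bar v_2$ is compactly supported in the chart. Integrating its derivative gives $\langle v_1,v_2\rangle=O(\mu^{1/2})$. Hence $\|\tilde v\|^2=1+O(\mu^{1/2})$.
\end{proof}

\section{A basis adapted to the KAM tori}\label{basissec}

\subsection{The invariant tori}

Let $\Cc$ be the set of $\theta\in[-10,10]$ such that $\nu=\alpha+\beta\mu(1+\theta/100)$ satisfies
\[
\dist(q\nu,\Z)\ge c_0\mu q^{-25}\quad\text{for all integers }q\ge1.
\]
Each $q$ removes at most $Cq$ intervals, which we call \emph{gaps}, of length at most $200c_0|\beta|^{-1}q^{-26}$. Here $C$ does not depend on $\mu$. We fix $c_0$ small, independently of $\mu$, so that in particular the gaps have total length less than $1/10$. Put $\delta=\mu^{1/5}$.

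\begin{proposition}\label{kamprop}
There is $\rho\in(0,\rho_0/4)$ such that for all small $\mu$ there are real functions $\Theta(\xi)$ and $\phi(x,\xi)$, defined for $\xi\in\R^2$ and $x\in\T^2$, with the following properties.
\begin{enumerate}
\item $\Theta-\zeta_2$ is bounded by $\delta$, and is $\delta$-Lipschitz as a function of $\zeta$.
\item $\phi$ has compact support in $\xi$, and
\[
\|\phi(\cdot,\xi)\|_{4\rho}\le\delta\mu,\qquad\|\phi(\cdot,\xi)-\phi(\cdot,\xi')\|_{4\rho}\le\delta|\xi-\xi'|.
\]
\item Call $\xi$ a \emph{KAM action} if $\xi\in B_5$ and $\Theta(\xi)\in\Cc$. For such $\xi$, the function $p_0(x,\xi+\nabla_x\phi)$ is equal to a constant $E(\xi)$. Moreover there is a diffeomorphism $\varphi(x)$ with $\|\varphi-x\|_{4\rho}\le\delta$, which takes the vector field $\p_\xi p_0(x,\xi+\nabla_x\phi)$ to a constant field $\omega$, and $|l\cdot\omega|\ge c_0\mu|l|^{-25}$ for $l\in\Z^2\setminus\{0\}$.
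\end{enumerate}
\end{proposition}

\begin{proof}
1) Write $\xi=(1,0)+\mu\Xi$. By \eqref{Pform},
\[
(p_0-1)/\mu=2\Xi_1+2\alpha\Xi_2+\mu^{1/2}q_3+\mu q_4+O(\mu^{3/2})
\]
on a complex neighborhood of $\T^2\times B_{10}$ which, in these variables, does not depend on $\mu$. Only modes $e^{il\cdot x}$ with $|l_2|\le4$ occur in $q_3$ and $q_4$. For these modes $|l_1+\alpha l_2|$ is bounded below unless $l=0$. The term $q_3$ has mean zero and does not depend on $\Xi_1$. The terms of order $\mu^2$ in $p_0$ which contain $\ell$ are $\ell^2+\ell(\kappa y^2-\eta^2)$, and $\eta^2-\kappa y^2=(\p_{x_1}+\alpha\p_{x_2})(y\eta)$ has mean zero. So two averaging steps give the Birkhoff normal form
\begin{equation}\label{BNF}
p_0=(1+\ell(\xi))^2+\beta\xi_2^2+O(\mu^{5/2}).
\end{equation}
The change of variables is a composition of Hamiltonian time-one maps. In the variables $(x,\Xi)$ it is $O(\mu^{1/2})$-close to the identity on a fixed complex domain.

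The integrable part of \eqref{BNF} has frequency
\[
\omega(\xi)=2(1+\ell)(1,\nu),\qquad\nu=\alpha+\frac{\beta\xi_2}{1+\ell}.
\]
This identifies $\beta$ with the twist coefficient. The map $\Xi\mapsto\omega$ is affine, and its linear part is $\mu$ times a fixed matrix, which is invertible because $\beta\ne0$. Define $\Theta_0$ by $\nu=\alpha+\beta\mu(1+\Theta_0/100)$. Then $\Theta_0-\zeta_2=O(\mu)$ in $C^1$ as a function of $\zeta$ on $B_{10}$. If $\Theta_0(\xi)\in\Cc$, then $\omega(\xi)$ satisfies the Diophantine condition in (3).

2) Expand $(p_0-1)/\mu$, in Birkhoff coordinates, around the action with frequency $\omega$. Apply Theorem \ref{poschel} with $R=\mu^{1/4}$ and $a=c_0\mu$, and with the image of the interior of $B_7$ as the frequency domain. The perturbation has size $O(\mu R^2+\mu^{3/2})=O(\mu^{3/2})$, so the small parameter in that theorem is $O(\mu^{1/4})$.

Now undo the Birkhoff transformation. For each $\xi\in B_6$ with $\Theta_0(\xi)\in\Cc$ we obtain a Lagrangian invariant torus with frequency $\omega(\xi)$,
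\[
\varphi\mapsto\big(\varphi+X_\xi(\varphi),\ \xi+\mu Y_\xi(\varphi)\big).
\]
On a fixed complex strip, $X_\xi$ and $Y_\xi$ are $O(\mu^{1/4})$, and so are their Lipschitz constants with respect to $\Xi$.

3) Invert $x=\varphi+X_\xi(\varphi)$ on a smaller strip. The torus becomes the graph of a closed form $\mathcal I(\xi)+\nabla\phi_\xi(x)$, where $\mathcal I(\xi)$ is constant and $\phi_\xi$ has mean zero. Both $\mathcal I(\xi)-\xi$ and $\phi_\xi$ are $O(\mu^{5/4})$, with Lipschitz constants $O(\mu^{1/4})$ in $\xi$.

Whitney's construction extends a Lipschitz map from a closed subset of $\R^2$ into a Banach space, increasing its bounds by an absolute factor. Extend both maps in this way and cut them off outside $B_9$. Cut off $\Theta_0-\zeta_2$ there as well. Then $\mathcal I$ is a bi-Lipschitz homeomorphism of $\R^2$ close to the identity. We take $\Theta=\Theta_0\circ\mathcal I^{-1}$ and $\phi(\cdot,\xi)=\phi_{\mathcal I^{-1}(\xi)}$.
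\end{proof}

Let $\Cc_h$ be obtained from $[-10,10]$ by removing the $h^{3/4}$-neighborhoods of the gaps with $q\le h^{-1/3}$. There are $O(h^{-2/3})$ such gaps, so
\begin{equation}\label{Ch}
|\Cc\setminus\Cc_h|\le Ch^{1/12}.
\end{equation}

\begin{definition}
A point $n\in\Lambda$ is \emph{good} if $n\in B_4$ and $\dist(\Theta(hn),\Cc_h)\le\frac12h^{3/4}$.
\end{definition}

The gaps with $q>h^{-1/3}$ have total length $O(h^8)$. So if $n$ is good, then $\Theta(hn)$ is within $O(h^8)$ of $\Cc$. Since $\xi\mapsto(\zeta_1,\Theta)$ is bi-Lipschitz, $hn$ is then within $O(h^8)$ of a KAM action.

\subsection{Lagrangian states}

For $n\in\Lambda$ put $S_n(x)=hn\cdot x+\phi(x,hn)$. If $\|a\|_{2\rho}\le2$, a contour shift gives
\begin{equation}\label{fourier}
|\langle e^{iS_n/h}a,e_m\rangle|\le2e^{\delta\mu/h-\rho|m-n|}.
\end{equation}
The point of the next lemma is that the $O(h^7)$ error has the same phase as the state and a holomorphic amplitude.

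\begin{lemma}\label{actionlem}
Let $n\in B_4$ and $\|a\|_{2\rho}\le2$. Up to a negligible error,
\[
H(e^{iS_n/h}a)=e^{iS_n/h}F,\qquad\Big\|F-\sum_{j=0}^6h^j\Lc_ja\Big\|_\rho\le Ch^7.
\]
The $\Lc_j$ are differential operators. Their coefficients are bounded and holomorphic on $|\Im x|<3\rho$, and are Lipschitz functions of finitely many derivatives of $S_n$ of order at least one. With $\mathcal V(x)=\p_\xi p_0(x,\nabla S_n)$,
\[
\Lc_0=p_0(x,\nabla S_n),\qquad\Lc_1=\mathcal V\cdot D+\tfrac1{2i}\operatorname{div}\mathcal V.
\]
\end{lemma}

\begin{proof}
Expand $p=\sum_kp^k(x;h)\zeta^k$ over multi-indices $k$, so that $\|p^k\|_{\rho_0}\le C50^{-|k|}$. For a small $c_1>0$ define the differential operator
\[
Q=\sum_{|k|\le c_1/h}p^k(x;h)\,\zeta(hD)^k.
\]
For $m\in B_5$, the vector $(H-Q)e_m$ is negligible by Lemma \ref{symbollem}. For $m\notin B_5$, the right hand side of \eqref{fourier} is at most $2e^{-c|\zeta(hm)|/h}$, since $\delta$ is small. For these $m$ we also have $\|Qe_m\|\le C|\zeta(hm)|^{c_1/h}$. So $(H-Q)(e^{iS_n/h}a)$ is negligible if $c_1<c/2$. We take
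\[
F=\sum_{|k|\le c_1/h}p^k\,\zeta(\nabla S_n+hD)^ka.
\]

On $|\Im x|<3\rho$ we have $|\zeta(\nabla S_n)|\le5$. Apply Cauchy's estimate to each of the $|k|$ factors, reducing the strip by $\rho/|k|$ each time. For any complex $h'$ this gives
\[
\|\zeta(\nabla S_n+h'D)^ka\|_\rho\le2(5+C|h'||k|)^{|k|}.
\]
Decrease $c_1$ so that $Cc_1\le1/2$, and use Cauchy's estimate on the circle $|h'|=1/(C|k|)$. The Taylor remainder of order $7$ in $h'$, at $h'=h$, is at most $C'(h|k|)^76^{|k|}$. This is summable against $50^{-|k|}$. Together with the expansion of $p$, it gives the expansion of $F$. The term of order $h$ is
\[
\mathcal V\cdot D+\tfrac1{2i}\operatorname{tr}(\p_\xi^2p_0\,\nabla^2S_n)+p_1,
\]
and the formula for $p_1$ gives the stated form of $\Lc_1$.
\end{proof}

We call a uniformly bounded operator on $\ell^2(\Lambda)$ \emph{$d$-local} if, after a negligible modification, its entries vanish when $|\zeta(hm)-\zeta(hn)|>d$. These ranges add under composition. By \eqref{banded}, $H$ is $d$-local for every fixed $d>0$.

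\begin{proposition}\label{basisprop}
There are amplitudes $a_n$ such that the operator $U$ defined by $Ue_n=\Psi_n:=e^{iS_n/h}a_n$ has the following properties.
\begin{enumerate}
\item $U$ is invertible, and $U$, $U^{-1}$ and $A:=U^{-1}HU$ are $\frac1{10}$-local.
\item After a negligible modification of $A$, for all $n\in B_4$ and $m\in\Lambda$,
\begin{align}
|A_{mn}|&\le Ce^{-\rho|m-n|/2},\label{Aall}\\
|A_{mn}-E_n\one_{m=n}|&\le Ch^7e^{-\rho|m-n|/2}\qquad\text{if $n$ is good}.\label{Agood}
\end{align}
Here $E_n$ is real, and $E_n=E(\xi)+O(h^2)$ for a KAM action $\xi=hn+O(h^8)$.
\end{enumerate}
\end{proposition}

\begin{proof}
1) If $n$ is not good, put $a_n=1$. If $n$ is good, choose a KAM action $\xi=hn+O(h^8)$. Replacing $\nabla S_n$ by $\xi+\nabla\phi(\cdot,\xi)$ changes the coefficients of the $\Lc_j$ by $O(h^8)$, and we make this replacement. Then $\Lc_0=E(\xi)$. With $a^0=(\det\p_x\varphi)^{1/2}$ we have
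\[
\Lc_1(a^0f)=a^0\,\omega\cdot D_\varphi f.
\]
For $j=1,\dots,5$, solve
\[
\Lc_1a^j=\sum_{i=2}^{j+1}(E^i-\Lc_i)a^{j+1-i}.
\]
The constant $E^{j+1}$ is chosen so that the right hand side, divided by $a^0$, has mean zero in $\varphi$. By the Diophantine condition, each equation has a solution which is bounded on a slightly smaller strip, uniformly in $n$. Put
\[
a_n=\sum_{j=0}^5h^ja^j,\qquad E_n=E(\xi)+\sum_{i=2}^6h^iE^i.
\]

For all $n$ we now have $\|a_n-1\|_{2\rho}=O(\mu^{1/5})$. For $n\in B_4$, Lemma \ref{actionlem} gives, up to a negligible error,
\begin{equation}\label{HPsi}
H\Psi_n=e^{iS_n/h}F_n,\qquad\|F_n\|_\rho\le C,\qquad\|F_n-E_na_n\|_\rho\le Ch^7\ \text{ for good }n.
\end{equation}
Since $H$ is self-adjoint, $\Im E_n=O(h^7)$. We replace $E_n$ by its real part.

2) By Proposition \ref{kamprop}(2),
\[
\|(S_n-S_m)/h-(n-m)\cdot x\|_{4\rho}\le\delta|n-m|.
\]
Shifting the contour to $\Im x=\rho(n-m)/|n-m|$ when $m\ne n$, we obtain
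\begin{equation}\label{pairing}
|\langle e^{iS_n/h}F,\Psi_m\rangle|\le2\|F\|_\rho\,e^{-(\rho-\delta)|m-n|}.
\end{equation}
If we first subtract $e^{i(n-m)\cdot x}$ from the integrand, the same shift gives
\[
|\langle\Psi_n,\Psi_m\rangle-\one_{m=n}|\le\big((1+O(\mu^{1/5}))e^{\delta|m-n|}-1\big)e^{-\rho|m-n|}.
\]
So the Gram matrix $\mathcal G=U^*U$ equals $1+O(\mu^{1/5})$ in the Banach algebra of matrices with norm
\[
\sum_{l\in\Z^2}e^{\rho|l|/2}\sup_n|\mathcal G_{n+l,n}|.
\]
By a Neumann series, $\mathcal G^{-1}$ is bounded in this algebra. In particular $U$ is bounded above and below. Since $\Psi_n=e_n$ for all but finitely many $n$, the operator $U-1$ has finite rank. Hence $U$ is invertible, and $U^{-1}=\mathcal G^{-1}U^*$.

By \eqref{fourier}, $U$ and $U^*$ are $O(\mu^{1/5})$-local, while $\mathcal G^{-1}$ is $d$-local for every $d>0$. This proves (1). For (2), apply $\mathcal G^{-1}U^*$ to \eqref{HPsi}, and use \eqref{pairing} with $F=F_n$ and with $F=F_n-E_na_n$.
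\end{proof}

\section{The barrier estimate}\label{barriersec}

\subsection{Decay across the tori}

Fix a Lebesgue density point $\theta_0\in(-\frac12,\frac12)$ of $\Cc$. The \emph{barrier} of width $w$ is
\[
\Rc_w=\{n\in\Lambda:|\zeta_1|\le1,\ |\Theta-\theta_0|\le w\}.
\]
We say that $E$ is \emph{nonresonant} for $\Rc_w$ if
\begin{equation}\label{nonres}
\|(A-E)f\|\ge h^6\|f\|\quad\text{for all $f$ supported in }\Rc_w.
\end{equation}

\begin{proposition}\label{barrier}
There are $w_0,c>0$ such that the following holds for small $h$ and $h^{1/13}\le w\le w_0$. Suppose that
\begin{equation}\label{inner}
Hu=Eu,\qquad\|u\|=1,\qquad|E-1|\le\mu/500,\qquad\|u\|_{\ell^2(\zeta_2\le-2)}\ge h^2,
\end{equation}
and that $E$ is nonresonant for $\Rc_w$. Then there is a nonzero $v\in C^\infty(M)$, supported within distance $O(\mu^{1/2})$ of $\gamma$, with
\[
\|(-h^2\Delta_g-E)v\|_{L^2}\le e^{-cw/h}\|v\|_{L^2}.
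\]
\end{proposition}

\begin{proof}
1) \emph{A commutator formula.} Put $\tilde u=U^{-1}u$, so that $A\tilde u=E\tilde u$. By Lemma \ref{ellipticlem} and locality, $\tilde u$ is negligible on $\{|\zeta_1|>1/2\}$. Let
\[
X=\{n\in B_3:|\zeta_1|\le1/2\}.
\]
Let $\chi$ be a bounded function on $\Lambda$ which is constant on each of $\{\zeta_2\ge2\}$ and $\{\zeta_2\le-2\}$. Since $A$ is $\frac1{10}$-local,
\begin{equation}\label{comm}
\big((A-E)\chi\tilde u\big)_m=\one_{\{|\zeta_1(hm)|\le1\}}\sum_{n\in X}A_{mn}(\chi_n-\chi_m)\tilde u_n+O_{\ell^2}\big(e^{-c_2/h}\sup|\chi|\big),
\end{equation}
with $c_2>0$ independent of $\chi$. We may assume that the entries in this sum satisfy \eqref{Aall} and \eqref{Agood}.

2) \emph{The weight.} Choose $w_0<1/2$ small. By \eqref{Ch} and the choice of $\theta_0$, each half of $[\theta_0-w,\theta_0+w]$ meets $\Cc_h$ in a set of measure at least $w/2$. On this interval define
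\[
G(\theta)=\min\big(|\Cc_h\cap[\theta_0-w,\theta]|,\ |\Cc_h\cap[\theta,\theta_0+w]|\big),
\]
and put $G=0$ elsewhere. Then $G$ is $1$-Lipschitz, it is constant on every interval which misses $\Cc_h$, and $G\ge w/4$ when $|\theta-\theta_0|\le w/4$. Put
\[
d_n=\sigma G(\Theta(hn))/h.
\]
We choose $\sigma>0$, independent of $h$ and $w$, so that $|d_m-d_n|\le\rho|m-n|/8$ and $d_n\le c_2/h$.

We claim that for $n\in X$ and all $m$,
\begin{equation}\label{key}
|A_{mn}|\,|e^{d_n}-e^{d_m}|\le Ch^7e^{-\rho|m-n|/4}e^{d_n}.
\end{equation}
In all cases $|e^{d_n}-e^{d_m}|\le e^{d_n}e^{\rho|m-n|/8}$, and we may assume $m\ne n$. If $n$ is good, the claim follows from \eqref{Agood}. If $n$ is not good, then $G$ is constant within distance $\frac12h^{3/4}$ of $\Theta(hn)$. So the left hand side vanishes unless $|m-n|\ge ch^{-1/4}$, and then the claim follows from \eqref{Aall}.

3) \emph{Decay.} Apply \eqref{comm} with $\chi=\one_{\Rc_w}e^d$, and put $f=\chi\tilde u$. On $\{|\zeta_1|\le1\}$ we have $\chi=e^d-\one_{\Lambda\setminus\Rc_w}$. The indicator function contributes $O(1)$ to \eqref{comm}. For the other term we use \eqref{key}, Schur's test, and $\|e^d\tilde u\|_{\ell^2(X)}\le\|f\|+\|\tilde u\|$. With \eqref{nonres} this gives
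\[
h^6\|f\|\le\|(A-E)f\|\le Ch^7\|f\|+C.
\]
So $\|f\|\le Ch^{-6}$, and therefore
\begin{equation}\label{middle}
\|\tilde u\|_{\ell^2(X\cap\{|\Theta-\theta_0|\le w/4\})}\le Ch^{-6}e^{-\sigma w/(4h)}.
\end{equation}

4) \emph{The cut.} Apply \eqref{comm} again, now with $\chi=\one_{\{\Theta\le\theta_0\}}$. The terms with $|\Theta(hn)-\theta_0|\le w/4$ are bounded by \eqref{middle}. In the remaining terms, $\chi_n\ne\chi_m$ forces $|m-n|\ge cw/h$, and we use \eqref{Aall}. So $v_1=U\chi\tilde u$ satisfies
\[
\|(H-E)v_1\|\le Ch^{-6}e^{-cw/h}.
\]
By locality, $v_1$ is negligible on $\{|\zeta_1|>1\}\cup\{\zeta_2>2\}$. Also $u-v_1=U(1-\chi)\tilde u$ is negligible on $\{\zeta_2\le-2\}$. In particular $\|v_1\|\ge h^2/2$, and $v_1$ is negligible on $\{\zeta_2\le-100\}$, where $u$ vanishes. Remove these negligible parts, normalize, and apply Lemma \ref{transferlem}. Since $w\ge h^{1/13}$, the powers of $h$ are absorbed by decreasing $c$.
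\end{proof}

\subsection{Test energies}\label{testsec}

To find eigenvectors satisfying \eqref{inner}, we carry out Section \ref{basissec} a second time with $\mu'=\mu/10$ in place of $\mu$. The resulting objects are marked with primes. A \emph{test energy} is a number $E_n'$, where $n$ is good for $\mu'$ and $|\zeta_1'|\le1/2$. By \eqref{Ch}, test energies exist for all small $h$.

\begin{lemma}\label{testlem}
For each test energy $E_n'$ there is a unit vector $\psi$, supported in $B_5'$, with $\|(P-E_n')\psi\|\le Ch^7$. Moreover there is a pair $(u,E)$ which satisfies \eqref{inner} and $|E-E_n'|\le h^6$.
\end{lemma}

\begin{proof}
Let $\psi$ be the normalized restriction of $\Psi_n'$ to $B_5'$. The part removed is negligible by \eqref{fourier}. By Lemma \ref{symbollem}, the vectors $H'\psi$, $P\psi$ and $H\psi$ agree up to negligible errors. So the first claim follows from \eqref{HPsi}, and it also holds with $H$ in place of $P$.

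By the spectral theorem, at least half of the mass of $\psi$ lies in eigenspaces of $H$ with eigenvalues within $h^6$ of $E_n'$. Their total dimension is $O(h^{-2})$, so one of the unit eigenvectors $u$ has $|\langle u,\psi\rangle|\ge ch$. Now $B_5'\subset\{\zeta_2\le-2\}$. Finally,
\[
E_n'=1+2\ell(hn)+O(\mu^{6/5}),\qquad|2\ell(hn)|\le\mu/1000,
\]
which gives $|E-1|\le\mu/500$.
\end{proof}

\section{Proof for almost every metric, Theorem \ref{qmthm}(2)}\label{aesec}

Scale each $g_\tau$ so that $\gamma_\tau$ has length $2\pi$. The zeros of $d\alpha/d\tau$ are isolated. So, possibly reversing $\tau$, it is enough to work on a small compact interval on which $\dot\alpha=d\alpha/d\tau>0$. There $b$, $V$ and $Z$ can be chosen analytic in $\tau$. Fix $C_1\ge2+2\max\alpha$.

Let $H_{\rm in}(\tau)$ and $H_{\rm bar}(\tau)$ be the matrices of the operator $P^{\rm tr}$ from the proof of Lemma \ref{symbollem}, in the basis $e_n$, restricted respectively to the index sets
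\[
\{|hn_1-1|\le C_1\mu,\ 0<hn_2\le\mu/5\},\qquad\{|hn_1-1|\le C_1\mu,\ \mu/2\le hn_2\le2\mu\}.
\]
These sets do not depend on $\tau$, and both matrices are Hermitian. The proof of \eqref{small} is valid for $\tau$ in a fixed complex neighborhood of the interval. By Schur's test and Cauchy's estimate, each matrix has $\tau$ derivative
\[
2\dot\alpha N_2+O(\mu^{3/2}).
\]
By the min-max principle, the ordered eigenvalues of $H_{\rm bar}$ have derivative at least $\dot\alpha\mu-O(\mu^{3/2})$. Those of $H_{\rm in}$ have derivative at most $\frac25\dot\alpha\mu+O(\mu^{3/2})$. For small $\mu$, each of the $O(h^{-4})$ differences therefore increases at a rate bounded below independently of $h$. It follows that
\begin{equation}\label{separated}
\dist\big(\operatorname{spec}H_{\rm in}(\tau),\operatorname{spec}H_{\rm bar}(\tau)\big)\ge h^5
\end{equation}
outside a set of $\tau$ of measure $O(h)$.

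Restrict $\mu$ and $h$ to powers of $2$. By the Borel--Cantelli lemma, for almost every $\tau$ the bound \eqref{separated} holds for all small $\mu$ and all $h<h_0(\mu,\tau)$. Fix such a $\tau$. Given $\Omega$, fix $\mu$ so small that the previous sections apply to $g_\tau$ and produce functions supported in $\Omega$.

Take any test energy, and let $\psi,u,E$ be as in Lemma \ref{testlem}. The vector $\psi$ is also an $O(h^7)$ quasimode of $H_{\rm in}$, so $\dist(E,\operatorname{spec}H_{\rm in})\le2h^6$. By \eqref{separated},
\[
\dist(E,\operatorname{spec}H_{\rm bar})\ge h^5/2.
\]
Let $f$ be a unit vector supported in $\Rc_{w_0}$. Then $Uf$ is negligible outside $B_3$. On vectors supported in $B_3$, the operators $H$ and $H_{\rm bar}$ agree up to a negligible error. So $\|(A-E)f\|\ge ch^5$, and $E$ is nonresonant for $\Rc_{w_0}$.

Proposition \ref{barrier} with $w=w_0$ and $h=2^{-j}$ now gives the required quasimodes, with $\lambda_j=\sqrt E/h$. \qed

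\section{Proof for every metric, Theorem \ref{qmthm}(1)}\label{everysec}

With no parameter to vary, we show instead that there are more well separated test energies than lattice points in a thin barrier. Fix $0<\e<1/78$. In the two lemmas below all objects are those constructed with $\mu'$, and we omit the primes.

Choose a KAM action $\xi^*$ such that $\zeta_1(\xi^*)=0$ and $\Theta(\xi^*)$ is a density point of $\Cc$ in $(-\frac12,\frac12)$. Let $\mathcal N$ be the set of good $n$ with $|hn-\xi^*|\le h^\e$. By \eqref{Ch}, the points $\xi$ within $h^\e/2$ of $\xi^*$ with $\Theta(\xi)\in\Cc_h$ fill an area at least $ch^{2\e}$. The nearest point of $h\Lambda$ to any of them is good. Hence
\begin{equation}\label{manygood}
\#\mathcal N\ge ch^{2\e-2}.
\end{equation}

\begin{lemma}\label{Klem}
There is a function $K(\xi)=\xi_1k(\xi_2/\xi_1)$, smooth near $\xi^*$ and independent of $h$, such that $K>0$, $\p_1K\ne0$ and $k''\ne0$ there, and
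\[
E_n=K(hn)^2+O(h^2)\qquad\text{for }n\in\mathcal N.
\]
\end{lemma}

\begin{proof}
We work in the Birkhoff coordinates of \eqref{BNF}. The KAM tori are graphs in these coordinates as well, and they have the same actions, since the change of variables is exact symplectic. Fix an integer $j\ge2/\e$.

Start from the torus with action $\xi^*$, and solve the Hamilton--Jacobi equation in powers of $\xi-\xi^*$. At each order we must solve $\omega\cdot\p_\varphi f=f_0-\langle f_0\rangle$, where $\langle\cdot\rangle$ is the mean in $\varphi$. The Diophantine condition allows this. We obtain $\Phi(x,\xi)$ and $F(\xi)$, both polynomial in $\xi$, with
\[
p_0(x,\xi+\nabla_x\Phi)=F(\xi)+O(|\xi-\xi^*|^j).
\]
Differentiating once and twice at $\xi^*$ gives
\[
\nabla F(\xi^*)=\omega,\qquad\nabla^2F(\xi^*)=\big\langle\p_x\varphi\;\p_\xi^2p_0\;(\p_x\varphi)^T\big\rangle.
\]
By \eqref{BNF}, at $\xi^*$ we have $F=1$, $\p_2F=2\alpha$ and $\p_2^2F=2(\alpha^2+\beta)$, up to errors $O(\mu^{1/5})$. So $\p_2^2\sqrt F=\beta+O(\mu^{1/5})$ is nonzero there.

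Suppose that $p_0$ equals a constant $E$ on the graph of a closed form $\xi+\nabla\psi$, with $\xi$ near $\xi^*$. Evaluating at a critical point of $\psi-\Phi(\cdot,\xi)$ shows that
\begin{equation}\label{graph}
E=F(\xi)+O(|\xi-\xi^*|^j).
\end{equation}
Now take a KAM torus with action $\xi$ near $\xi^*$, and dilate it in the fibers of $T^*M$ by $t=\xi_1^*/\xi_1$. The result is a Lagrangian graph with energy $t^2E(\xi)$. By \eqref{exact} its action is $t\xi$. So \eqref{graph} gives
\[
E(\xi)=K(\xi)^2+O(|\xi-\xi^*|^j),\qquad k(v):=\frac{F(\xi_1^*,\xi_1^*v)^{1/2}}{\xi_1^*}.
\]
We have shown that $k''\ne0$, and $\p_1K=k-vk'=1+O(\mu)$. The formula for $E_n$ follows from Proposition \ref{basisprop}(2).
\end{proof}

\begin{lemma}\label{distinctlem}
Among the numbers $E_n$ with $n\in\mathcal N$, there are at least $ch^{5\e-2}$ which are pairwise $h^2$-separated.
\end{lemma}

\begin{proof}
Define $G(u,\lambda)$ implicitly by $K(G(u,\lambda),u)=\lambda$. It is homogeneous of degree one, so $\det\nabla^2G=0$. We have $G_\lambda=1/\p_1K\ne0$. Also $G_{uu}\ne0$, because $\nabla^2K$ has rank one with radial kernel, and the level curves of $K$ are transversal to the radial direction. Therefore $f(u,v)=G(u,k(v))$ satisfies
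\[
\det\nabla^2f=G_{uu}G_\lambda k''\ne0
\]
at $u=v=\xi_2^*/\xi_1^*$.

Suppose that $m,n\in\mathcal N$ and $|E_n-E_m|\le h^2$. By Lemma \ref{Klem} and homogeneity, $|K(n)-K(m)|\le Ch$. Hence
\[
\Big|m_1f\Big(\frac{n_2}{m_1},\frac{m_2}{m_1}\Big)-n_1\Big|\le Ch.
\]
Apply Theorem \ref{huang} with $q=2m_1\le C/h$ and $a=(2n_2,2m_2)$. These data determine the pair $(m,n)$. So the number of pairs is at most
\[
C(h\cdot h^{-3}+h^{-2-\e})\le Ch^{-2-\e}.
\]
Divide $\R$ into intervals of length $h^2$. By \eqref{manygood} and the Cauchy--Schwarz inequality, at least $ch^{4\e-4}/h^{-2-\e}$ of them contain some $E_n$. Keeping every other occupied interval proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qmthm}(1)]
We return to the unprimed objects. Given $\Omega$, fix $\mu$ small, and put $w=h^{6\e}$. By Lemmas \ref{testlem} and \ref{distinctlem}, there is a set $\mathcal E$ of eigenvalues of $H$, pairwise $\frac12h^2$-separated, each with an eigenvector satisfying \eqref{inner}, such that
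\[
ch^{5\e-2}\le\#\mathcal E\le Ch^{-2}.
\]

Suppose that \eqref{nonres} fails for every $E\in\mathcal E$. Then there are unit vectors $\psi_E\in U\ell^2(\Rc_w)$ with $\|(H-E)\psi_E\|\le Ch^6$. Since $H$ is self-adjoint, $|\langle\psi_E,\psi_{\tilde E}\rangle|\le Ch^4$ for $E\ne\tilde E$. Their Gram matrix is therefore $1+O(h^2)$, so they are linearly independent. This gives
\[
ch^{5\e-2}\le\#\Rc_w\le Cwh^{-2}=Ch^{6\e-2},
\]
which is false for small $h$.

So some $E\in\mathcal E$ is nonresonant for $\Rc_w$. Proposition \ref{barrier} gives a quasimode supported in $\Omega$ with error $\exp(-ch^{6\e-1})$. Take $h=2^{-j}$ and $\lambda_j=\sqrt E/h$. Since $\e$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\appendix
\section{Two Quoted Theorems}\label{appendix}

The first is the KAM theorem with parameters, \cite[Theorem A]{Pos}, for two degrees of freedom and Diophantine exponent $25$. For a bounded open set $O\subset\R^2$, let $O_a$ consist of those $\omega\in O$ at distance at least $a$ from $\p O$ which satisfy $|l\cdot\omega|\ge a|l|^{-25}$ for all $l\in\Z^2\setminus\{0\}$.

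\begin{theorem}[P\"oschel]\label{poschel}
Let $0<a,R,s\le1$. Suppose $\mathcal P(\varphi,I;\omega)$ is real analytic on the complex domain $|\Im\varphi|<s$, $|I|<R$, $\dist(\omega,O_a)<a$. Suppose also that $\e_0=\sup|\mathcal P|/(aR)$ is sufficiently small, depending only on $s$. Then for each $\omega\in O_a$ there is a parameter $\tilde\omega$ such that the Hamiltonian $\tilde\omega\cdot I+\mathcal P(\varphi,I;\tilde\omega)$ has a Lagrangian invariant torus
\[
\varphi\mapsto(\varphi+X_\omega(\varphi),Y_\omega(\varphi)),
\]
on which the flow is $\dot\varphi=\omega$. The maps $X_\omega,Y_\omega$ are real analytic on $|\Im\varphi|<s/2$. There $X_\omega$, $Y_\omega/R$ and $(\tilde\omega-\omega)/a$ are bounded by $C_s\e_0$, and are Lipschitz in $\omega$ with constant $C_s\e_0/a$.
\end{theorem}

The second is the upper bound in the main theorem of \cite{Hu}, for surfaces in $\R^3$.

\begin{theorem}[Huang]\label{huang}
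Let $f$ be a smooth real function near $z_0\in\R^2$ with $\det\nabla^2f(z_0)\ne0$. There is a disc $\mathcal D$ centered at $z_0$ such that for all $\e>0$, $Q\ge1$ and $0\le\eta<1/2$,
\[
\#\big\{(a,q)\in\Z^2\times\N:\ q\le Q,\ a/q\in\mathcal D,\ \dist(qf(a/q),\Z)\le\eta\big\}\le C\eta Q^3+C_\e Q^{2+\e}.
\]
\end{theorem}

\end{document}
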